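\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\meas}{\operatorname{Meas}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lel}{\lessapprox}

\title[Critical growth for the quantum harmonic oscillator]{The critical growth for the reducibility of the 1d quantum harmonic oscillator with a time-periodic potential}
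\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $|x|^{2/3}$ is the critical growth for time-periodic perturbations of the one-dimensional quantum harmonic oscillator. If the potential is smooth in time and grows at most like $|x|^\mu$ with $\mu<2/3$, the equation is reducible in $L^2(\R)$ for almost every frequency. The potential may have any size and need only be measurable in $x$. For every $\mu>2/3$ there is a smooth potential for which, at every nonzero frequency and coupling, the Floquet operator has absolutely continuous spectrum and Sobolev norms grow polynomially.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the equation
\begin{equation}\label{eq}
i\partial_t\psi=-\partial_x^2\psi+x^2\psi+\epsilon V(x,\omega t)\psi,\qquad (t,x)\in\R^2,
\end{equation}
with $\epsilon\in\R$ and $\omega\in\R\setminus\{0\}$. The real potential $V(x,\theta)$ is measurable in $x$ and smooth in $\theta\in\T=\R/2\pi\Z$, and for some $\mu\in[0,1)$
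\begin{equation}\label{growth}
|\partial_\theta^rV(x,\theta)|\le C_r\la x\ra^\mu,\qquad r=0,1,2,\dots
\end{equation}
We ask for which $\mu$ this bound alone makes \eqref{eq} reducible to an autonomous diagonal equation for typical $\omega$.

The stability problem for \eqref{eq} goes back to Enss--Veseli\'c \cite{EV} and Combescure \cite{Com}. Small quasi-periodic potentials were treated under exponential, polynomial and logarithmic decay in \cite{Wan}, \cite{GT} and \cite{WL} respectively. Eliasson asked whether boundedness of $V$ is enough (see \cite{HW}). Haus and Wang \cite{HW}, whose paper is our starting point, proved reducibility for small bounded potentials with $|\partial_xV|\le C\la x\ra^\delta$, $\delta<1$.

The results for unbounded potentials require a special structure in $x$. Bambusi \cite{Bam} treats symbols, for instance potentials with $|\partial_x^rV|\le C_r\la x\ra^{\mu-r}$, $\mu<1$. Liang--Luo \cite{LL} treat terms $\la x\ra^\mu e^{ikx}$ with $\mu<1/3$. Xu--Luo--Wang--Liang \cite{XLWL} treat terms $\la x\ra^\mu e^{ik|x|^\beta}$, with $\mu<2/9$ when $\beta=4/3$. These works use KAM schemes and need $\epsilon$ small. Without smallness, Howland \cite{How89} excluded absolutely continuous Floquet spectrum for systems whose gaps grow, but the gaps of the harmonic oscillator are constant.

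In the other direction, subquadratic perturbations can cause instability at resonant frequencies \cite{GY,Del,Mas}. At Diophantine frequencies, subquadratic symbols cannot make Sobolev norms grow polynomially \cite{BGMR}.

\subsection{Main theorems and related results}

Let $H_0=-\partial_x^2+x^2$, let $h_j$ be the Hermite functions, and let $\cH^s$ be the domain of $H_0^{s/2}$. The Floquet operator is
\[
K=\omega D+H_0+\epsilon V(x,\theta)\quad\text{on }L^2(\R\times\T),\qquad D=-i\partial_\theta .
\]

\begin{theorem}\label{main}
Let $V$ satisfy \eqref{growth} with $\mu<2/3$, and let $\epsilon\in\R$. Then \eqref{eq} is reducible in $L^2(\R)$ for almost every $\omega$.

That is, there are a strongly continuous family of unitary operators $\Psi(\theta)$, $\theta\in\T$, and real numbers $\lambda_j^\infty$ such that $\psi$ solves \eqref{eq} exactly when $\phi=\Psi(\omega t)^{-1}\psi$ solves
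\[
i\partial_t\phi=H^\infty\phi,\qquad H^\infty h_j=\lambda_j^\infty h_j .
\]
Moreover $\Psi(\cdot)h_j\in C^\infty(\T,\cH^2)$ for every $j$.
\end{theorem}

Expanding in the Floquet modes $\Psi(\cdot)h_j$ gives the following.

\begin{corollary}
For these $\omega$, the operator $K$ has pure point spectrum and every solution of \eqref{eq} is almost periodic in $L^2$. For a dense set of initial data in $L^2$, the solution is bounded in $\cH^2$.
\end{corollary}

The exponent $2/3$ cannot be increased, even for small $\epsilon$ and smooth $V$. Let $\zeta$ be a smooth even function which vanishes near $0$ and equals $1$ for $|x|\ge1$.

\begin{theorem}\label{unstable}
Let $2/3<\mu<1$ and
\[
V(x,\theta)=\zeta(x)|x|^\mu\cos\big(x|x|^{1/3}-\theta\big).
\]
For every $\epsilon\ne0$ and every $\omega\neq0$, the absolutely continuous spectrum of $K$ is $\R$. In particular the conclusion of Theorem \ref{main} fails. Moreover, there is a unit vector $\psi_*\in L^2$ such that every solution with $\la\psi_*,\psi(0)\ra\ne0$ satisfies
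\[
\liminf_{t\to+\infty}t^{-3s/4}\|\psi(t)\|_{\cH^s}>0\qquad\text{for all }s>0 .
\]
\end{theorem}

\begin{remark}
The case $\mu=0$ of Theorem \ref{main} answers Eliasson's question for one frequency, in the above sense of reducibility. The potential of Theorem \ref{unstable} satisfies $|\partial_xV|\le C\la x\ra^{\mu+1/3}$. Thus, for unbounded $V$, no condition $|\partial_xV|\le C\la x\ra^\delta$ with $\delta>1$ implies reducibility.
\end{remark}

\begin{remark}
Unlike \cite{HW}, we treat only one frequency. We do not claim that $\Psi$ is norm continuous, close to the identity, or bounded on $\cH^s$ for $s>0$. The endpoint $\mu=2/3$ is left open.
\end{remark}

\subsection{Paper novelties and outline}

At energy $N$ the turning points are at $|x|\approx\sqrt N$, and the Airy layer around them has energy scale $N^{1/3}\approx|x|^{2/3}$. A larger potential can trap the particle there and carry it away; this is Theorem \ref{unstable}. For a smaller potential we find, in each range $[N,2N]$, a window of energies which the particle cannot cross. The main points are the following.

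(I) We use $x$ as the evolution variable. Forward scattering is large, but it is removed exactly by a multiplication operator in $\theta$, without differentiating $V$ in $x$. Backscattering is small at a well chosen energy. The choice of the energy follows the almost everywhere WKB analysis of Christ--Kiselev \cite{CK}.

(II) The remaining perturbation need not be small compared with the small divisors. We show instead that it is small in a Banach algebra of matrices which are $\frac12$-H\"older in the angle and in the frequency, in Hilbert--Schmidt norm.

(III) We prove that smallness in this algebra produces a barrier. We cut the Fourier lattice into blocks, in the spirit of \cite{SS,How89}, but the couplings between blocks need not have small trace norm. Changing the energy moves the spectra on the two sides of a cut in the same direction, while changing $\omega$ moves them in opposite directions. Averaging in both parameters controls the couplings by their Hilbert--Schmidt norms. The one-parameter form of this argument is that of Combes--Hislop--Mourre \cite{CHM}.

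Section 2 states the barrier theorem and deduces Theorem \ref{main}; its last step removes double resonances by varying the frequency, as in \cite{BG}. Section 3 proves the barrier theorem, and Section 4 proves Theorem \ref{unstable}. The appendices contain an oscillatory integral estimate and three auxiliary lemmas.

\subsection{Notation}

We identify $L^2(\T)$ with $\ell^2(\Z)$, and write $\psi_k$, $V_n$ for Fourier coefficients in $\theta$. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_1$. We fix a smooth even function $\chi$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$.

The operators $H_0+\epsilon V(\cdot,\theta)$ have the common domain $\cH^2$, so \eqref{eq} has a unitary propagator $U(t,s)$. We put $T=2\pi/|\omega|$ and $U=U(T,0)$. As usual \cite{How79}, $K$ is defined by $(e^{-itK}\psi)(\theta)=U(\theta/\omega,\theta/\omega-t)\psi(\theta-\omega t)$. Its domain contains $C^\infty(\T,\cH^2)$, and $e^{-iTK}$ is unitarily equivalent to $1\otimes U$.

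The number $N$ is a large parameter, and constants never depend on it. We write $a\lesssim b$ for $a\le Cb$, and $a\lel b$ for $a\le C(\log N)^Cb$. For Hermitian matrices these are inequalities of quadratic forms. A quantity is $O(N^{-\infty})$ if it is $O(N^{-r})$ for every $r$.

\section{Barrier theorem and its application}

\subsection{Barrier theorem}

\subsubsection*{\bf Parameters}
Fix $\omega_0>0$ and $\varkappa\in(0,1/9]$, and set
\[
\eta=N^{-\varkappa},\qquad L=\eta N^{1/3},\qquad w=\eta L .
\]
The frequency $\omega$ and an energy shift $\xi$ vary in the rectangles
\[
\Pi=[\omega_0,2\omega_0]\times[-L,L]\ \subset\ \Pi'=[\omega_0/2,3\omega_0]\times[-2L,2L].
\]
For $\G\subset\Pi$, let $\G^+$ be the set of $(\omega,\xi)$ such that $|\omega-\omega_1|\le N^{-2/3}$ and $|\xi-\xi_1|\le N^{-1/3}$ for some $(\omega_1,\xi_1)\in\G$.

\subsubsection*{\bf Infinite matrices}
Given operators $A(\omega,\xi)$ on $\ell^2(\Z)$, $(\omega,\xi)\in\Pi'$, put
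\[
A(y)=e^{i\vartheta D}A(\omega,\xi)e^{-i\vartheta D},\qquad y=(\vartheta,\omega,\xi/L).
\]
Let $\varpi(z)=\min\{L|z|,\sqrt{L|z|}\}$. The space $\M$ is defined by the norm
\[
\|A\|_\M=\sup_{|\im\vartheta|\le1/w,\ (\omega,\xi)\in\Pi'}\|A(y)\|+\sup_{y\ne y'\text{ real}}\frac{\|A(y)-A(y')\|_{\HS}}{\varpi(y-y')}.
\]
Since $\|AB\|_{\HS}\le\|A\|\|B\|_{\HS}$, this is a unital Banach algebra. It is stable under adjoints. Conjugation by $e^{is\omega D}$ with $|s|\lesssim1$ is a Lipschitz change of $y$, so it is bounded on $\M$. Also $|A_{kk'}|\le\|A\|_\M e^{-|k-k'|/w}$.

\begin{theorem}\label{barrier}
Let $W\in\M$ be unitary with $\|W-1\|_\M\lel\eta$. Let $\Theta=t_*(\omega D-\xi)+c_*$, where $t_*\approx1$ and $c_*\in\R$ do not depend on $(\omega,\xi)$. Then there is $\G\subset\Pi$ with $\meas(\Pi\setminus\G)\lel\eta^{1/2}L$ such that, for all $(\omega,\xi)\in\G^+$ and $v\in\ell^2(\Z)$,
\[
\|\one_{|D|\le L/5}\,v\|\le N^2\|\one_{|D|\le L/2}(e^{2i\Theta}-W)v\|+O(N^{-\infty})\|v\| .
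\]
\end{theorem}

The proof is given in Section 3. To apply the theorem we use two terms. An operator $A$ is \emph{local} if $\|e^{sD}Ae^{-sD}\|\le N^C$ for $|s|\le1/w$. A vector $v$ is \emph{$r$-negligible} if $\|v\|\le N^C$ and $\|\one_{|D|\le rL}v\|=O(N^{-\infty})$. Both terms also apply to functions of $(x,\theta)$, with the $L^2$ norm in $x$. Since $L/w=N^\varkappa$, a local operator maps $r$-negligible vectors to $r'$-negligible vectors for each fixed $r'<r$.

\subsection{Application to the quantum harmonic oscillator on $\R$}

We absorb $\epsilon$ into $V$ and take $\varkappa=(2-3\mu)/18$, so that $N^{\mu/2}=\eta w$. For a suitable $\lambda\in[N,2N]$, we regard $(K-\lambda-\xi)\psi=0$ as a differential equation in $x$ with values in $L^2(\T)$.

Let $n_0=\eta^{-1/4}$ and $V^\flat=\sum_{|n|\le n_0}V_n(x)e^{in\theta}$. Put
\[
Q(x)=\omega D-\xi+V^\flat(x,\theta),\qquad \widetilde Q(x)=\chi(D/L)Q(x)\chi(D/L)=\sum_nv_n(x)M_n .
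\]
Here $v_n=V_n$ and $M_n=\chi(D/L)e^{in\theta}\chi(D/L)$ for $|n|\le n_0$. There is one more term, counted as a second copy of $n=0$, with $v_n=L$ and $M_n=\chi(D/L)^2(\omega D-\xi)/L$. With $\la x\ra_N=(1+x^2/N)^{1/2}$ we have
\begin{equation}\label{vn}
|v_n(x)|\le C_rL\la n\ra^{-r}\la x\ra_N^2\qquad\text{for all }r .
\end{equation}

\subsubsection*{\bf Choice of the energy}
Let $p(x)=\sqrt{\lambda-x^2}$, and define $x_0>0$ by $p(x_0)=N^{1/6}$. Let $f$ solve
\[
f''+p^2f=0,\qquad f(0)=\lambda^{-1/4},\quad f'(0)=i\lambda^{1/4}.
\]
Then $\im(\bar ff')=1$ and $f(-x)=\overline{f(x)}$. The next lemma is proved in Appendix A.

\begin{lemma}\label{energy}
One has $|f|^2\approx1/p$ on $[0,x_0]$. There is $\lambda\in[N,2N]$ such that, for every $n$ and every family of disjoint intervals $I\subset[0,x_0]$,
\begin{equation}\label{var}
\sum_I\big(\min_Ip\big)\Big|\int_Iv_n(\pm x)f(x)^2\,dx\Big|^2\lel\la n\ra^{-6}L^2N^{-1/2}.
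\end{equation}
\end{lemma}

We fix this $\lambda$. It does not depend on $(\omega,\xi)$. Define the travel time $\tau(x)=\frac12\int_x^{x_0}|f|^2$ and $t_0=\tau(0)\approx1$. Let $x(\tau)$ be the inverse function, extended evenly to $[-t_0,t_0]$. Since $\tau\lesssim p/\sqrt N$,
\begin{equation}\label{weight}
1+L\tau(x)\lesssim N^{-1/6}p(x).
\end{equation}

\subsubsection*{\bf Forward scattering}
For real functions $S_\pm(\theta)$ and $|s|\le t_0$, put
\begin{gather*}
F_\pm(s)=e^{-is(\omega D-\xi)}e^{iG_\pm(s,\theta)},\\
G_\pm(s,\theta)=S_\pm(\theta)-\int_0^sV^\flat(\pm x(s'),\theta+\omega s')\,ds'.
\end{gather*}
These unitary operators solve $\partial_sF_\pm=-iQ(\pm x(s))F_\pm$. We want
\begin{equation}\label{match}
F_\mp(-t_0)^{-1}F_\pm(t_0)=e^{ic_\pm}e^{-2it_0(\omega D-\xi)}
\end{equation}
with constants $c_\pm$. This is the homological equation $S_\pm(\theta)-S_\mp(\theta+2\omega t_0)=g_\pm(\theta)+c_\pm$, where
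\[
g_\pm(\theta)=\int_0^{t_0}V^\flat(\pm x(s),\theta+\omega s)\,ds+\int_{-t_0}^0V^\flat(\mp x(s),\theta+2\omega t_0+\omega s)\,ds .
\]
Take $c_\pm=-\hat g_\pm(0)$, which is independent of $(\omega,\xi)$. With $z_n=e^{2in\omega t_0}$, define
\[
S_\pm=\sum_{0<|n|\le n_0}\big(1-\chi(\eta^{-1/2}|1-z_n^2|)\big)\frac{\hat g_\pm(n)+z_n\hat g_\mp(n)}{1-z_n^2}\,e^{in\theta}.
\]
Call $\omega$ \emph{nonresonant} if $|1-z_n^2|\ge3\eta^{1/2}$ for $0<|n|\le n_0$. Then \eqref{match} holds. The resonant $\omega\in[\omega_0/2,3\omega_0]$ have measure $\lesssim\eta^{1/4}$. For all $\omega$, resonant or not, and each fixed $r$,
\begin{equation}\label{G}
|\partial_s^{j}\partial_\omega^l\partial_\theta^rG_\pm|\lesssim\eta^{-1}N^{\mu/2}=w\qquad(j,l\le1,\ |\im\theta|\le1/w).
\end{equation}
In particular $|\im G_\pm|\lesssim1$ in this strip, so $F_\pm$ and $F_\pm^{-1}$ are local.

\subsubsection*{\bf Backscattering}
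We work on $x\ge0$ and drop the subscript $+$. The other half-line is treated in the same way. Put
\[
Z_n(\tau)=F(\tau)^{-1}M_nF(-\tau),\qquad q(\tau)=-i\sum_n\frac{v_nf^2}{|f|^2}(x(\tau))\,Z_n(\tau).
\]

\begin{lemma}\label{back}
The propagator $\cT(\tau,\tau')$ of $\partial_\tau\cT=\left(\begin{smallmatrix}0&q^*\\q&0\end{smallmatrix}\right)\cT$ satisfies $\|\cT(\tau,\tau')-1\|_\M\lel\eta$ for $\tau,\tau'\in[0,t_0]$.
\end{lemma}

\begin{proof}
Write $M_n=e^{in\theta}m_n(D)$. The integral kernel of $Z_n(\tau)$ is
\[
e^{in(\theta+\omega\tau)-2i\tau\xi}\;e^{iG(-\tau,\theta')-iG(\tau,\theta)}\;\check m_n(z),\qquad z=\theta-\theta'+2\omega\tau .
\]
Here $|\partial_z^r\check m_n(z)|\lesssim L^{1+r}(1+L|z|_\T)^{-4}$, where $|\cdot|_\T$ is the distance to $2\pi\Z$. The same bound holds for the gradient of $\check m_n$ in $(\omega,\xi/L)$. Conjugation by $e^{i\vartheta D}$ adds $\vartheta$ to both $\theta$ and $\theta'$. By \eqref{G}, the $y$-gradient of $G(-\tau,\theta')-G(\tau,\theta)$ is $\lesssim w(\tau+|z|_\T)$. Hence the kernel satisfies
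\begin{equation}\label{kernel}
|\partial_\tau^j\nabla_y^lZ_n|\lesssim L^j\big(\la n\ra(1+L\tau)\big)^l\kappa(z),\qquad\kappa(z)=L(1+L|z|_\T)^{-2},
\end{equation}
for $j,l\le1$. For $l=0$ this also holds when $|\im\vartheta|\le1/w$.

Divide $[0,t_0]$ into intervals $I$ of length $\approx1/L$, with left endpoints $\tau_I$. Fix $n$ and an interval $J\subset[0,t_0]$, and put
\[
A_I=\int_{I\cap J}\frac{v_nf^2}{|f|^2}Z_n\,d\tau,\qquad b_I=\sup_{I'\subset I\cap J}\Big|\int_{I'}\frac{v_nf^2}{|f|^2}\,d\tau\Big|,
\]
where $I'$ runs over intervals. We integrate by parts and use \eqref{kernel}. The kernel of $A_I$ is $\lesssim b_I\kappa(\theta-\theta'+2\omega\tau_I)$, and that of $\nabla_yA_I$ has the extra factor $\la n\ra(1+L\tau_I)$. The Schur test and the Cauchy--Schwarz inequality give
\[
\Big\|\sum_IA_I(y)\Big\|^2\lesssim\Big(\sum_Ib_I\Big)^2\lel\sum_I(1+L\tau_I)b_I^2 .
\]
Next, $\int\kappa\lesssim1$ and $\sum_I\kappa(z+2\omega\tau_I)\lesssim L$. Thus for any numbers $c_I$,
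\[
\Big\|\sum_Ic_I\kappa(\cdot+2\omega\tau_I)\Big\|_{L^2(\T)}^2\lesssim L\sum_I|c_I|^2 .
\]
Use the gradient bound for those $I$ with $(1+L\tau_I)|y-y'|\le1$, and the bound on $A_I$ for the others. This gives
\begin{align*}
\Big\|\sum_I\big(A_I(y)-A_I(y')\big)\Big\|_{\HS}^2&\lesssim\la n\ra^2L\sum_Ib_I^2\min\{1,(1+L\tau_I)|y-y'|\}^2\\
&\lesssim\la n\ra^2\varpi(y-y')^2\sum_I(1+L\tau_I)b_I^2 .
\end{align*}
So $\|\sum_IA_I\|_\M^2\lel\la n\ra^2\sum_I(1+L\tau_I)b_I^2$.

Now sum over a family of disjoint intervals $J$. Since $d\tau=-\frac12|f|^2dx$, \eqref{var} and \eqref{weight} show that the sum is $\lel\la n\ra^{-4}L^2N^{-2/3}=\la n\ra^{-4}\eta^2$. By Minkowski's inequality in $n$,
\[
\sum_J\Big\|\int_Jq\,d\tau\Big\|_\M^2\lel\eta^2 .
\]
Also $\|q(\tau)\|_\M\lesssim L^{3/2}$ by \eqref{vn} and \eqref{kernel}. We conclude by Lemma \ref{young}, applied to $2\times2$ matrices over $\M$.
\end{proof}

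\begin{lemma}\label{turning}
There is a Hermitian operator $m$ on $L^2(\T)$ with the following properties.

(a) Let $\psi\in L^2(\T,\cH^2)$ solve $(H_0-\lambda+\widetilde Q)\psi=h$ for $x>x_0$. Then $\psi'(x_0)-m\psi(x_0)$ is the image of $h$ under a local operator, and $\psi|_{x>x_0}$ is the image of $(\psi(x_0),h)$ under a local operator.

(b) The operator $\mathfrak r=-(\bar f'-m\bar f)^{-1}(f'-mf)|_{x=x_0}$ is unitary, its two factors are local, and $\|e^{-iS}\mathfrak re^{iS}-e^{i\beta}\|_\M\lesssim\eta$. Here $\beta\in\R$ depends only on $N$ and $\lambda$.
\end{lemma}

\begin{proof}
Let $\cA$ be $H_0-\lambda$ on $(x_0,\infty)$ with the Dirichlet condition. We have $x^2-\lambda\ge2x_0(x-x_0)-N^{1/3}$, and the first zero of the Airy function has modulus greater than $2$. Hence $\cA\ge N^{1/3}$. Since $x^2\le\cA+\lambda$,
\[
\|\la x\ra_N\cA^{-1}\la x\ra_N\|\lesssim N^{-1/3}.
\]
Let $u_0=\chi(N^{1/6}(x-x_0))$ and $u=u_0-\cA^{-1}(H_0-\lambda)u_0$. Then $(H_0-\lambda)u=0$, $u(x_0)=1$ and $\|\la x\ra_Nu\|^2\lesssim N^{-1/6}$. Green's formula gives
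\begin{gather*}
\psi=u\psi(x_0)+\cA^{-1}(h-\widetilde Q\psi),\\
\psi'(x_0)=u'(x_0)\psi(x_0)+\int_{x_0}^\infty u\,(h-\widetilde Q\psi)\,dx .
\end{gather*}
By \eqref{vn}, the first equation is solved for $\la x\ra_N\psi$ by a Neumann series of ratio $O(LN^{-1/3})=O(\eta)$. The same holds after conjugation by $e^{sD}$, $|s|\le1/w$. This proves (a) with
\[
m=u'(x_0)-m_1,\qquad m_1=\sum_{r\ge0}\int_{x_0}^\infty u\,\widetilde Q(-\cA^{-1}\widetilde Q)^ru\,dx .
\]
Conjugating $m_1$ by $e^{-iS}$ replaces $\widetilde Q$ with $\sum v_nZ_n(0)$. By \eqref{kernel} at $\tau=0$, the operator $e^{-iS}m_1e^{iS}$ and its $y$-gradient have norm $\lesssim LN^{-1/6}$. Its rank is $O(L)$, and $\sqrt L\min\{1,|z|\}\le\varpi(z)$. So its norm in $\M$ is $\lesssim LN^{-1/6}=\eta N^{1/6}$.

Finally, the number $\zeta_0=f'(x_0)/f(x_0)-u'(x_0)$ has imaginary part $|f(x_0)|^{-2}\approx N^{1/6}$, and $\mathfrak r=-(f/\bar f)(x_0)(\bar\zeta_0+m_1)^{-1}(\zeta_0+m_1)$. This gives (b).
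\end{proof}

\begin{proposition}\label{window}
There is $\G_N\subset\Pi$ with $\meas(\Pi\setminus\G_N)\lel\eta^{1/2}L$ such that the following holds. Let $(\omega,\xi)\in\G_N^+$, with $\omega$ nonresonant. If $(K-\lambda-\xi)\psi=0$ mode by mode and $\|H_0\psi_k\|\lesssim(N+|k|)^3$, then $\|\psi_k\|=O(N^{-\infty})$ for $|k|\le L/10$.
\end{proposition}

\begin{proof}
We first define $W$. Let $\mathfrak r^S=e^{-iS}\mathfrak re^{iS}$, $\cT=\cT(t_0,0)$ and
\[
W_+=e^{-i\beta}(\cT_{21}+\cT_{22}\mathfrak r^S)(\cT_{11}+\cT_{12}\mathfrak r^S)^{-1}.
\]
The two lemmas give $\|W_+-1\|_\M\lel\eta$. Since $\cT$ preserves the form $\|a\|^2-\|b\|^2$, the operator $W_+$ is unitary. Define $W_-$ in the same way from $V(-x,\theta)$ and $F_-$. We let $\G_N$ be the set given by Theorem \ref{barrier} for
\[
W=e^{2it_0\omega D}W_-e^{-2it_0\omega D}W_+,\qquad\Theta=2t_0(\omega D-\xi)-\beta-\tfrac12(c_++c_-).
\]

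Let $\psi^\flat=\one_{|D|\le L}\psi$. Then $Q\psi^\flat=\widetilde Q\psi^\flat$. The function $h=(H_0-\lambda+Q)\psi^\flat$ is $\frac9{10}$-negligible, by the rapid decay of $V_n$. Define $a(x),b(x)$ by $\psi^\flat=fa+\bar fb$ and $\partial_x\psi^\flat=f'a+\bar f'b$. They are supported in $|k|\le L$, and
\begin{align*}
2ia'&=|f|^2Qa+\bar f^2\widetilde Qb-\bar fh,\\
-2ib'&=|f|^2Qb+f^2\widetilde Qa-fh .
\end{align*}
On $[0,x_0]$ put $a=F(-\tau)\tilde a$ and $b=F(\tau)\tilde b$. Then $(\tilde a,\tilde b)$ solves the system of Lemma \ref{back}, with a source obtained from $h$ by local operators.

Write $\equiv$ for equality up to a $\frac34$-negligible vector. Lemma \ref{turning} gives $\tilde b\equiv\mathfrak r^S\tilde a$ at $\tau=0$. By Duhamel's formula, at $x=0$,
\[
b(0)\equiv e^{i\beta}F_+(t_0)W_+F_+(-t_0)^{-1}a(0).
\]
The reflection $x\mapsto-x$ exchanges $a$ and $b$, so also
\[
a(0)\equiv e^{i\beta}F_-(t_0)W_-F_-(-t_0)^{-1}b(0).
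\]
By \eqref{match}, the vector $v=F_+(-t_0)^{-1}a(0)$ satisfies $(e^{2i\Theta}-W)v\equiv0$. Its norm is at most $N^C$. Hence $v$ is $\frac15$-negligible by Theorem \ref{barrier}. Duhamel's formula and Lemma \ref{turning}(a) recover $\psi^\flat$ on $\R$ from $(v,h)$ by local operators. So $\psi^\flat$ is $\frac1{10}$-negligible.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

After replacing $\theta$ by $-\theta$ if necessary, it suffices to treat $\omega\in[\omega_0,2\omega_0]$. We use the scales $N_l=100^l$. Say that $(\omega,E)$ is \emph{$N$-good} if $(\omega,E-\lambda-\omega k)\in\G_N^+$ for some $k\in\Z$.

\emph{Step 1: spectrally almost every $E$ is good at all large scales.}
By mollification there is a function $g$ on $\R^2$, with $0\le g\le1$, which equals $1$ on $\Pi\setminus\G_N^+$, vanishes on $\G_N$, is supported in $\Pi^+$, and satisfies $|\partial_\omega^j\partial_\xi^rg|\lesssim N^{2j/3+r/3}$. Then $\int g\lel\eta^{1/2}L$. By Poisson summation,
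\[
g_N(\omega,E):=\frac\omega L\sum_{k}g(\omega,E-\lambda-\omega k)=\sum_{n}\gamma_n(T)e^{inT(E-\lambda)},
\]
where $\gamma_n(T)=L^{-1}\int g(\omega,\xi)e^{-inT\xi}d\xi$ and $T=2\pi/\omega$. We have $g_N\ge1$ where $(\omega,E)$ is not $N$-good. Moreover
\[
|\gamma_n|\lesssim\la nN^{-1/3}\ra^{-5},\qquad|\gamma_n'|\lesssim(|n|L+N^{2/3})\la nN^{-1/3}\ra^{-5}.
\]
Fix $j$, and let $\mathfrak m_\omega$ be the measure on $\R/\omega\Z$ with $\int e^{-inTE}d\mathfrak m_\omega=\la h_j,U^nh_j\ra$. Then
\[
\iint g_N\,d\mathfrak m_\omega\,dT=\sum_n\int e^{-inT\lambda}\gamma_n(T)\la h_j,U^{-n}h_j\ra\,dT .
\]
The term $n=0$ is $\lel\eta^{1/2}$. In the other terms we integrate by parts once and use Lemma \ref{period}. Their sum is at most
\[
\frac CN\sum_{n\ne0}\Big(L+\frac{N^{2/3}}{|n|}+|n|^{3/2}\Big)\la nN^{-1/3}\ra^{-5}\lesssim N^{-1/6}.
\]
These bounds are summable over $N=N_l$, for each $j$. Recall that $e^{-iTK}$ is equivalent to $1\otimes U$. So for almost every $\omega$, outside a set of $E$ with zero spectral projection for $K$, the pair $(\omega,E)$ is $N_l$-good for all large $l$. By Borel--Cantelli, almost every $\omega$ is also nonresonant at all large scales.

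\emph{Step 2: double resonances.}
Let $K_l$ and $K_l'$ be the compressions of $K$ to the modes
\[
|k|\le4N_l/\omega_0\qquad\text{and}\qquad-4N_{l+2}/\omega_0\le k\le-25N_l/\omega_0
\]
respectively. Both are bounded below by $H_0/2-CN_l$. So only the first $O(N_l^2)$ eigenvalues of each can be smaller than $2\omega_0+1$.

Since $\partial_\omega K=D$, the min-max principle shows that the difference between an ordered eigenvalue of $K_l$ and one of $K_l'$ increases in $\omega$ with slope at least $1$. The set of $\omega$ for which two such eigenvalues below $2\omega_0+1$ are within $N_l^{-5}$ therefore has measure $O(N_l^{-1})$. For almost every $\omega$ this happens for only finitely many $l$.

\emph{Step 3: decay.}
Fix $\omega$ as in Steps 1 and 2, and an $E$ which is good at all large scales. Let $\psi\neq0$ be a generalized eigenfunction at $E$, in the sense of Lemma \ref{expansion}. We show that $\psi\in C^\infty(\T,\cH^2)$. By shifting $k$ we may assume $0\le E<\omega$.

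For large positive $k$ we have $\|\la x\ra^\mu(H_0+\omega k-E)^{-1}\|\lesssim k^{-1/2}$. The equation gives
\[
\|\la x\ra^\mu\psi_k\|\le C_rk^{-1/2}\sum_n\la n\ra^{-r}\|\la x\ra^\mu\psi_{k-n}\| .
\]
Iterating from the polynomial bound, we see that $\psi_k$ decays rapidly as $k\to+\infty$.

For negative $k$ we apply Proposition \ref{window} to a shift of $\psi$. For each large $l$ it gives $k_l$ with $N_l/(3\omega_0)\le-k_l\le3N_l/\omega_0$ such that $\|\psi_k\|=O(N_l^{-\infty})$ for $|k-k_l|\le N_l^{1/5}$. By interpolation with the bound on $\|H_0\psi_k\|$, the same holds for $\|\la x\ra^\mu\psi_k\|$.

Let $\psi^{(l)}$ be the restriction of $\psi$ to $k_l\le k\le4N_l/\omega_0$, and let $\phi^{(l)}$ be its restriction to $k_{l+2}\le k\le k_{l+1}$. Since $\psi$ is $O(N_l^{-\infty})$ near the endpoints of these intervals and $V_n$ decays rapidly,
\[
(K_l-E)\psi^{(l)}=O(N_l^{-\infty}),\qquad(K_l'-E)\phi^{(l)}=O(N_l^{-\infty}).
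\]
The norms $\|\psi^{(l)}\|$ are bounded below, so $E$ is within $O(N_l^{-\infty})$ of the spectrum of $K_l$. By Step 2, $\|(K_l'-E)^{-1}\|\le2N_l^5$. Hence $\phi^{(l)}=O(N_l^{-\infty})$. Thus $\psi_k$ decays rapidly in $L^2$. By interpolation and the equation, it also decays rapidly in $\cH^2$, as claimed.

By Lemma \ref{expansion}, spectrally almost every $E$ is therefore an eigenvalue. So $K$ and $U$ have pure point spectrum. No eigenvalue lies in a set with zero spectral projection, so Step 3 applies to every eigenfunction of $K$. Choose an orthonormal basis $\varphi_j$ with $U\varphi_j=e^{-iT\lambda_j^\infty}\varphi_j$, and set
\[
\Psi(\omega t)h_j=e^{it\lambda_j^\infty}U(t,0)\varphi_j .
\]
This family is periodic, unitary and strongly continuous, and it gives the stated conjugacy. Each $\Psi(\cdot)h_j$ is an eigenfunction of $K$, so it belongs to $C^\infty(\T,\cH^2)$. \qed

\section{Proof of the barrier theorem via spectral averaging}

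As in \cite{FGP}, we use the Cayley transform $B=-i(1+W)^{-1}(1-W)$. It is Hermitian, $\|B\|_\M\lel\eta$, and
\begin{equation}\label{cayley}
(e^{2i\Theta}-W)(1+iB)=i(e^{2i\Theta}+1)(\tan\Theta+B).
\end{equation}
This identity is algebraic. It holds for any $W$ close to $1$ and any diagonal $\Theta$ which avoids the poles of the tangent.

In this section $y=(\omega,\xi/L)\in\R^2$. We restrict $B$ to $|k|\le L$ and multiply it by a fixed smooth cutoff in $y$, equal to $1$ on $\Pi$ and supported in $\Pi'$. We keep the name $B$. Since $\|B\|_{\HS}\lel\eta\sqrt L$, the bound $\|B(y)-B(y')\|_{\HS}\lel\eta\varpi(y-y')$ now holds on $\R^2$.

\subsection{Decomposition of the perturbation}

Let $\varphi$ be the real Schwartz function on $\R^2$ with Fourier transform $\chi(|\cdot|)$, and put $\varphi_\nu(y)=\nu^2\varphi(\nu y)$. For dyadic $\nu\in[1,N]$ define
\[
B_1=B*\varphi_1,\qquad B_\nu=B*(\varphi_\nu-\varphi_{\nu/2})\quad(\nu\ge2),\qquad\sigma_\nu=1+\nu/L .
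\]
Then $\|B_\nu\|\lel\eta$, $B_\nu=B_\nu*\varphi_{2\nu}$, and $\|B-\sum_\nu B_\nu\|\lesssim L/N$. We claim that
\begin{equation}\label{besov}
\int\sum_{k,k'}\big(\sigma_\nu^2|k-k'|+\sigma_\nu\nu\big)|B_\nu(y)_{kk'}|^2\,dy\lel\eta^2L .
\end{equation}
For the second term, $\int\|B_\nu\|_{\HS}^2dy\lel\eta^2\varpi(1/\nu)^2\lesssim\eta^2L/(\nu\sigma_\nu)$. If $\nu\ge L$, the first term is bounded by a constant times the second. If $\nu\le L$, we use
\[
\sum_{k,k'}|k-k'||B_{kk'}|^2\lesssim\int_0^1\|e^{i\vartheta D}Be^{-i\vartheta D}-B\|_{\HS}^2\,\frac{d\vartheta}{\vartheta^2}\lel\eta^2L .
\]

Let $\ell=\lfloor L/\log N\rfloor$, and choose $j\in\{1,\dots,\ell\}$ uniformly at random. The points of $j+\frac12+\ell\Z$ are called \emph{cuts}. They divide $\Z$ into \emph{blocks}. Let $\Lambda$ be the union of the blocks contained in $[-L/2,L/2]$. From now on matrices are restricted to $\Lambda$. Let $X$ be the diagonal matrix of distances to the nearest cut. Let $B_\nu^{\rm cut}$ be the part of $B_\nu$ which connects adjacent blocks.

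\begin{lemma}\label{split}
There are Hermitian block diagonal matrices $C_\nu(y)$ and $Y_\delta(y)$, $\delta\ge0$, such that
\begin{gather}
B=Y_0+\sum_\nu(C_\nu+B_\nu^{\rm cut})*\varphi_{2\nu}+O(N^{-2/3})\quad\text{in operator norm},\label{dec}\\
\|Y_\delta\|\lel\eta,\qquad\pm\partial Y_\delta\lel\eta\min\{\delta^{-1},X\}\quad(\partial=\partial_\delta,\partial_{y_1},\partial_{y_2}),\label{light}\\
\E_j\int\sigma_\nu\|C_\nu(y)\|_1\,dy\lel\eta.\label{heavy}
\end{gather}
\end{lemma}

\begin{proof}
The entries of $B_\nu$ between distinct nonadjacent blocks are $O(N^{-\infty})$. For dyadic $s\ge1$, let $B_{\nu,s}$ be the block diagonal part of $B_\nu$, compressed to $\{X\ge s/2\}$. The whole block diagonal part is
\[
B_{\nu,1}=B_{\nu,2\nu}+\sum_{s\le\nu}(B_{\nu,s}-B_{\nu,2s}).
\]
Split each $B_{\nu,s}-B_{\nu,2s}$ spectrally, according to whether the eigenvalues exceed $\eta s/\nu$ in modulus. Let $C_\nu$ be the sum of the parts with large eigenvalues. Then
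\[
\|C_\nu\|_1\le\sum_{s\le\nu}\frac{\nu}{\eta s}\|B_{\nu,s}-B_{\nu,2s}\|_{\HS}^2\le\sum_{s\le\nu}\frac{2\nu}{\eta s}\|\one_{X<s}B_\nu\|_{\HS}^2 .
\]
A given site has $X<s$ with probability $\lesssim s/\ell$. So \eqref{heavy} follows from \eqref{besov}.

The part with small eigenvalues lies between $\pm(\eta s/\nu)\one_{X\ge s/2}$. Therefore
\[
\pm(B_{\nu,1}-C_\nu)\lel\eta\min\{1,X/\nu\}.
\]
Put $Y_\delta=\sum_\nu\chi(\nu\delta)\,(B_{\nu,1}-C_\nu)*\varphi_{2\nu}$. Each derivative costs a factor $\nu$, and only $\nu\le3/\delta$ contribute. This gives \eqref{dec} and \eqref{light}.
\end{proof}

\subsection{Spectral averaging in two parameters}

Fix a cut $k_c$, with adjacent blocks $I_-$ on its left and $I_+$ on its right. Put $X_c=|D-k_c|\ge X$. The constant vector fields
\[
\partial_u=-(t_*L)^{-1}\partial_{y_2},\qquad\partial_\alpha=t_*^{-1}\big(\partial_{y_1}+(k_c/L)\partial_{y_2}\big)
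\]
satisfy $\partial_u\Theta=1$, and $\partial_\alpha\Theta=\pm X_c$ on $I_\pm$. For $\gamma\ge1/N$ and $\delta\ge0$, define on each of the two blocks
\begin{gather*}
R(\gamma,\delta)=-\big(\tan(\Theta+i\gamma+i\delta X_c)+Y_\delta\big)^{-1},\qquad\rho=\im R,\\
P(\gamma,\delta)=\int_0^2\frac{\rho(\gamma+t,\delta)}{\min\{1,\gamma+t\}}\,dt .
\end{gather*}
A subscript $\pm$ indicates the block. The two blocks may carry different parameters $(\gamma_\pm,\delta_\pm)$.

\begin{lemma}\label{average}
Let $1\le\nu\le N$, $\sigma=\sigma_\nu$ and $y'\in\R^2$. Let $\Av$ be the average over $y$ with density proportional to $\nu^2\la\nu(y-y')\ra^{-3}$. Then $\Av P_\pm\lel\sigma$. For every constant matrix $A:\ell^2(I_+)\to\ell^2(I_-)$,
\begin{equation}\label{two}
\Av\tr(P_-AP_+A^*)\lel\sum_{k,k'}\Big(\sigma^2+\frac{\sigma\nu}{|k-k'|}\Big)|A_{kk'}|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We write $Z\prec P$ if $|\la v,Zv'\ra|\lesssim\|P^{1/2}v\|\|P^{1/2}v'\|$ for all $v,v'$. If $Z_\pm\prec P_\pm$, then $|\tr(Z_-AZ_+A^*)|\lesssim\tr(P_-AP_+A^*)$. Integration by parts gives
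\begin{equation}\label{parts}
|\Av\partial_uh|\lesssim\sigma\Av|h|,\qquad|\Av\partial_\alpha h|\lesssim\nu\Av|h| .
\end{equation}

(1). \emph{Pointwise bounds.} For real $a$ and $b>0$,
\[
\tanh b\le\im\tan(a+ib)\le|\tan(a+ib)|\le\coth b,
\]
and $|\tan'(a+ib)|\le b^{-1}\im\tan(a+ib)$. Let $\Gamma=\im\tan(\Theta+i\gamma+i\delta X_c)$. Then
\[
\rho=R\Gamma R^*=R^*\Gamma R\le\Gamma^{-1},\qquad\Gamma\gtrsim\min\{1,\gamma+\delta X_c\}.
\]
It follows that $\partial_\gamma R\prec\rho/\gamma$. For $\gamma\ge1$ we have $\|R\|\lesssim1\lesssim\rho$, so $P\gtrsim1$ always. Integrating from $\gamma$ to $\gamma+1$ gives the first of the bounds
\begin{equation}\label{RP}
R\prec P,\qquad P\lel1+(\gamma+\delta X_c)^{-1}.
\end{equation}
The second follows from $\rho\le\Gamma^{-1}$.

The tangent term is annihilated by $\partial_\gamma-i\partial_u$, and on $I_\pm$ by $\partial_\delta\mp i\partial_\alpha$. By \eqref{light}, $\|\partial_uY_\delta\|\lel\eta$. Since $X_c\le N$ and $\gamma\ge1/N$, we also have $\min\{\delta^{-1},X\}\lesssim\Gamma/(\delta+N^{-2})$. So, with $\eta'=\eta(\log N)^C$,
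\begin{equation}\label{CR}
(\partial_\gamma-i\partial_u)R\prec\frac{\eta'\rho}{\min\{1,\gamma\}},\qquad(\partial_\delta\mp i\partial_\alpha)R_\pm\prec\frac{\eta'\rho_\pm}{\delta+N^{-2}}.
\end{equation}

(2). \emph{One block.} For a unit vector $v$, let $h(\gamma)=\Av\la v,R(\gamma,\delta)v\ra$. Then $|h|\lesssim1$ for $\gamma\ge1$. For $\gamma\le1$ we have $\|R\|\lesssim1/\gamma$, so \eqref{parts} and \eqref{CR} give $|h'|\lesssim(\sigma+\eta'\im h)/\gamma$. Thus
\[
\sup\im h\lesssim(\sigma+\eta'\sup\im h)\log N .
\]
Hence $\Av\rho\lel\sigma$ and $\Av P\lel\sigma$.

Split the entries of $A$ according to which index is farther from $k_c$. That index is at distance at least $|k-k'|/2$. Use \eqref{RP} on its block, and $\Av P\lel\sigma$ on the other block. For $0\le t\le1$ we get
\begin{align}
\Av\tr(P_-AP_+A^*)&\lel\sigma\sum_{k,k'}\Big(1+\frac1{(t+N^{-2})|k-k'|}\Big)|A_{kk'}|^2&&\text{if }\delta_\pm\ge t,\label{ap1}\\
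\Av\tr(P_-AP_+A^*)&\lel\frac{\sigma}{t+N^{-1}}\|A\|_{\HS}^2&&\text{if }\gamma_\pm\ge t.\label{ap2}
\end{align}

(3). \emph{Two blocks.} Let $\cF$ be the supremum of $\Av\tr(\rho_-A\rho_+A^*)$ over all $\gamma_\pm\ge1/N$ and $\delta_\pm\ge0$. It is finite. Replacing one or both of the $\rho_\pm$ by $P_\pm$ gives a quantity $\lel\cF$. So it suffices to bound $\cF$. We have
\[
2\tr(\rho_-A\rho_+A^*)=\operatorname{Re}\tr(R_-^*AR_+A^*)-\operatorname{Re}\tr(R_-AR_+A^*).
\]

Let $J_1(t)=\Av\tr(R_-^*AR_+A^*)$, with $\delta_\pm$ replaced by $\delta_\pm+t$. Both $R_-^*$ and $R_+$ satisfy \eqref{CR} with the same operator $\partial_\delta-i\partial_\alpha$. By \eqref{parts},
\[
|J_1'(t)|\lel\nu\Av\tr(P_-AP_+A^*)+\frac{\eta\cF}{t+N^{-2}} .
\]
Integrate over $[0,1/\nu]$, and use \eqref{ap1} for the first term and for $J_1(1/\nu)$. This gives
\[
|J_1(0)|\lel\sigma\sum_{k,k'}\Big(1+\frac\nu{|k-k'|}\Big)|A_{kk'}|^2+\eta\cF .
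\]

Let $J_2(t)=\Av\tr(R_-AR_+A^*)$, with $\gamma_\pm$ replaced by $\gamma_\pm+t$. Using $\partial_\gamma-i\partial_u$ and \eqref{ap2} in the same way,
\[
|J_2'(t)|\lel\frac{\sigma^2\|A\|_{\HS}^2+\eta\cF}{t+N^{-1}}\quad(0\le t\le1),\qquad|J_2(1)|\lesssim\|A\|_{\HS}^2 .
\]
Hence $|J_2(0)|\lel\sigma^2\|A\|_{\HS}^2+\eta\cF$. We take the supremum over the parameters. The terms $\eta\cF$ can be absorbed, because $\eta$ is a negative power of $N$. This proves \eqref{two}.
\end{proof}

\subsection{Proof of Theorem \ref{barrier}}

For $\delta=0$ the matrices above do not depend on the choice of $k_c$. Let $R$ and $P$ be the direct sums of $R(1/N,0)$ and $P(1/N,0)$ over the blocks of $\Lambda$. Let $\E$ be the average over $j$ and over $(\omega,\xi)\in\Pi$. Lemma \ref{average} with $\nu=1$ gives $\E\tr P\lel L$.

We have $|\varphi_{2\nu}(y-y')|\lesssim\nu^2\la\nu(y-y')\ra^{-3}$ and $\|P^{1/2}C_\nu P^{1/2}\|\le\tr(P|C_\nu|)$. Fubini's theorem, Lemma \ref{average} and \eqref{heavy} give
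\[
\E\|P^{1/2}(C_\nu*\varphi_{2\nu})P^{1/2}\|\lel\E_j\int\sigma_\nu\|C_\nu(y')\|_1\,dy'\lel\eta .
\]
For the couplings, use the Cauchy--Schwarz inequality in the convolution, and apply \eqref{two} to $B_\nu^{\rm cut}(y')$ at each cut. The expected number of cuts between $k$ and $k'$ is $|k-k'|/\ell$. Hence, by \eqref{besov},
\begin{multline*}
\E\|P^{1/2}(B_\nu^{\rm cut}*\varphi_{2\nu})P^{1/2}\|_{\HS}^2\\
\lel\frac1\ell\int\sum_{k,k'}\big(\sigma_\nu^2|k-k'|+\sigma_\nu\nu\big)|B_\nu(y')_{kk'}|^2\,dy'\lel\eta^2 .
\end{multline*}
Together with \eqref{dec}, this gives $\E\|P^{1/2}(B-Y_0)P^{1/2}\|\lel\eta$. Let $\G$ be the set of points of $\Pi$ at which, for some $j$,
\begin{equation}\label{good}
\|P\|\le\eta^{-1/2}L=\eta^{1/2}N^{1/3},\qquad\|P^{1/2}(B-Y_0)P^{1/2}\|\le\eta^{1/2}.
\end{equation}
By Markov's inequality, $\meas(\Pi\setminus\G)\lel\eta^{1/2}L$.

Now let $(\omega,\xi)\in\G^+$. Choose a nearby point $(\omega_1,\xi_1)\in\G$ and a corresponding $j$. We evaluate $B$, $Y_0$, $R$ and $P$ at that point. Put $\Theta_1=\Theta(\omega_1,\xi_1)+i/N$. Let $\Delta$ be the diagonal matrix equal to $e^{2i(\Theta_1-\Theta(\omega,\xi))}$ for $|k|\le L$ and to $1$ elsewhere. Then $\|\Delta-1\|\lesssim N^{-1/3}$.

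Let $B'$ be the Cayley transform of $\Delta W(\omega,\xi)$ on $\ell^2(\Z)$. The bound on $\|W-1\|_\M$ gives $|B'_{kk'}|\le e^{-|k-k'|/w}$, and $\|B'-B\|\lesssim N^{-1/3}$ on $\Lambda$. Write $v=(1+iB')z$. We have $|e^{2i\Theta_1}+1|\gtrsim1/N$, so \eqref{cayley} gives
\begin{equation}\label{src}
\|\one_\Lambda(\tan\Theta_1+B')z\|\lesssim N\|\one_{|D|\le L/2}(e^{2i\Theta}-W)v\| .
\end{equation}

Let $H$ be the block tridiagonal part of $\tan\Theta_1+B'$ on $\Lambda$. Then $H=-R^{-1}+A$, where $A$ is block tridiagonal and $\|P^{1/2}AP^{1/2}\|\lesssim\eta^{1/2}$ by \eqref{good}. Since $R\prec P$,
\[
H^{-1}=-\sum_{n\ge0}R(AR)^n,\qquad\|R(AR)^n\|\lesssim N^{1/3}(C\eta^{1/2})^n .
\]
The $n$-th term connects only blocks at most $n$ apart. The sites $|k|\le L/4$ are at least $\frac15\log N$ blocks away from the two end blocks of $\Lambda$. So the corresponding part of $H^{-1}$ is $O(N^{-\infty})$.

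The difference $H\one_\Lambda z-\one_\Lambda(\tan\Theta_1+B')z$ has norm $\lesssim\|z\|$. Up to $O(N^{-\infty})\|z\|$, it is supported in the end blocks. Hence \eqref{src} gives
\[
\|\one_{|D|\le L/4}\,z\|\lesssim N^{4/3}\|\one_{|D|\le L/2}(e^{2i\Theta}-W)v\|+O(N^{-\infty})\|v\| .
\]
The theorem follows from $v=(1+iB')z$ and the decay of $B'_{kk'}$. \qed

\section{Proof of Theorem \ref{unstable}}

Since $V(-x,\theta)=V(x,-\theta)$, we may assume $\omega>0$. Let $\theta_0=\pi$ if $\epsilon>0$, and $\theta_0=2\pi$ if $\epsilon<0$. We follow one well of $\epsilon V$. For large $t$, define its position $X$, the width $\ell$ of its ground state, and two small parameters by
\[
X=(\omega t+\theta_0)^{3/4},\qquad\ell^{-4}=\tfrac89|\epsilon|X^{\mu+2/3},\qquad h=X^{1/3}\ell,\qquad r=\ell/X .
\]
Then $h\approx X^{-(3\mu-2)/12}$ is a negative power of $t$, because $\mu>2/3$. Also $r\lesssim h^3$.

Put $y=(x-X)/\ell$ and
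\[
\psi=\ell^{-1/2}\exp\Big(\tfrac i2\dot X\ell y+\tfrac i4\dot\ell\ell y^2+i\int_0^t\big(\tfrac14\dot X^2-X^2+|\epsilon|X^\mu\big)\Big)\,u(y,t).
\]
This unitary change of variables turns \eqref{eq} into $i\partial_tu=\ell^{-2}(-\partial_y^2+\mathcal V)u$. For $|ry|\le\frac12$,
\begin{align*}
\mathcal V(y,t)={}&\frac9{8h^2}\Big[1-(1+ry)^\mu\cos\Big(h\,\frac{(1+ry)^{4/3}-1}r\Big)\Big]\\
&+\big(2h^3+\tfrac12\ddot X\ell^3\big)y+\big(\ell^4+\tfrac14\ddot\ell\ell^3\big)y^2 .
\end{align*}
For each $J\ge3$, Taylor's formula gives in this region
\[
\mathcal V=y^2+\sum_{j=1}^Jc_j(t)y^j+O(h^{J-1}|y|^{J+1}).
\]
Each $c_j$ is a finite sum of multiples of powers of $X$, all of them $O(h)$. So $c=(c_1,\dots,c_J)$ satisfies $c=O(h)$ and $\dot c=O(h/t)$. For $|ry|\ge\frac12$, the potential $\mathcal V$ is bounded by a polynomial in $(y,t)$.

The lowest eigenvalue of $-\partial_y^2+y^2$ is simple, and its reduced resolvent preserves the polynomial multiples of $e^{-y^2/2}$. Truncating the Rayleigh--Schr\"odinger series gives real polynomials $\mathcal P(y,c)$ and $\mathcal E(c)$, with $\mathcal P(y,0)=\pi^{-1/4}$, such that
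\[
\Big\|\Big(-\partial_y^2+y^2+\sum_jc_jy^j-\mathcal E(c)\Big)\mathcal P(y,c)e^{-y^2/2}\Big\|\lesssim|c|^J .
\]
Take
\[
u=\exp\Big(-i\int^t\ell^{-2}\mathcal E(c)\Big)\mathcal P(y,c(t))\,e^{-y^2/2},
\]
and let $\psi_{\rm app}$ be the corresponding function of $(t,x)$. It solves \eqref{eq} with an error of $L^2$ norm $\lesssim\ell^{-2}h^{J-1}+h/t$. For large $J$ this is integrable in $t$. By Duhamel's formula, $\psi_*=\lim_{t\to\infty}U(0,t)\psi_{\rm app}(t)$ exists and has norm $1$, and
\[
\|U(t,0)\psi_*-\psi_{\rm app}(t)\|\to0 .
\]

For fixed $n\neq0$ we have $|X(t+nT)-X(t)|/\ell(t)\approx|n|/h\to\infty$. Therefore
\[
\la\psi_*,U^n\psi_*\ra=\lim_{l\to\infty}\la\psi_{\rm app}(lT),\psi_{\rm app}((l+n)T)\ra=0 .
\]
So the spectral measure of $\psi_*$ for $U$ is normalized Lebesgue measure on the circle. The operator $e^{-iTK}$ is equivalent to $1\otimes U$, and $K$ is equivalent to $K+\omega$. Hence the absolutely continuous spectrum of $K$ is $\R$.

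Finally, every solution satisfies $\la\psi_{\rm app}(t),\psi(t)\ra\to\la\psi_*,\psi(0)\ra$. On the other hand,
\[
|\la\psi_{\rm app}(t),\psi(t)\ra|\lesssim\|\la x\ra^{-s}\psi_{\rm app}(t)\|\,\|\psi(t)\|_{\cH^s}\lesssim t^{-3s/4}\|\psi(t)\|_{\cH^s}.
\]
This proves the lower bound. \qed

\appendix

\section{Proof of Lemma \ref{energy}}

Let $\Phi(x)=\int_0^xp$. The functions $p^{-1/2}e^{\pm i\Phi}$ solve $u''+p^2u=q_0u$, where $q_0=p^{1/2}(p^{-1/2})''=O(Np^{-4})$. On $[0,x_0]$ we have $\int_0^x|q_0|/p\lesssim\sqrt Np(x)^{-3}\le1$. Variation of constants and Gronwall's inequality give
\[
f=p^{-1/2}(a_1e^{i\Phi}+a_2e^{-i\Phi}),\qquad|a_1-1|+|a_2|\lesssim\sqrt Np^{-3}.
\]
The Wronskian gives $|a_1|^2-|a_2|^2=1$. Hence $|f|^2\approx1/p$ and
\begin{equation}\label{LG}
f^2=p^{-1}e^{2i\Phi}+O(\sqrt Np^{-4}).
\end{equation}

Let $v$ be a function independent of $\lambda$, with $|v|\le1$ on $[0,\sqrt{2N}]$. We claim that the supremum of $\sum_I(\min_Ip)|\int_Ivf^2|^2$ over disjoint families is bounded by a function of $\lambda$ whose mean on $[N,2N]$ is $\lel N^{-1/2}$. This suffices: apply the claim to each $v_n(\pm\cdot)$, using \eqref{vn} with $r=4$, sum with the weights $\la n\ra^6$, and choose $\lambda$ where the sum does not exceed its mean.

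There are $O(\log N)$ regions $M\le p^2\le2M$, with $M=2^lN^{1/3}$, and it suffices to treat intervals inside one of them. Such a region has length $\lesssim M/\sqrt N$. So the error in \eqref{LG} has $L^1$ norm $\lesssim1/M$ there. Its contribution is $\lesssim M^{-3/2}\le N^{-1/2}$.

For the main term, divide $[N,2N]$ into $O(N/M)$ intervals $\Omega$ of length at most $M/10$. For $\lambda\in\Omega$ the region lies in a fixed interval $I_\Omega$, of length $\lesssim M/\sqrt N$, on which $p^2\approx M$. For $x,x'\in I_\Omega$, the derivative
\[
\partial_\lambda\big(\Phi(x)-\Phi(x')\big)=\int_{x'}^x\frac{dx''}{2p(x'')}
\]
is monotone in $\lambda$ and has size $|x-x'|/\sqrt M$. The amplitude $(p(x)p(x'))^{-1}$ is also monotone in $\lambda$. By van der Corput's lemma, for every interval $I\subset I_\Omega$,
\[
\int_\Omega\Big|\int_I\frac{ve^{2i\Phi}}p\,dx\Big|^2d\lambda\lesssim\iint_{I\times I}\min\Big\{1,\frac1{\sqrt M|x-x'|}\Big\}dx\,dx'\lel\frac{|I|}{\sqrt M}.
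\]
Multiply by $\sqrt M$ and sum over all dyadic subintervals of $I_\Omega$ of length at least $N^{-2}$. The result is $\lel M/\sqrt N$. Summing over $\Omega$ and dividing by $N$ gives $\lel N^{-1/2}$.

It remains to pass to arbitrary intervals, which we do by the Rademacher--Menshov argument. Every subinterval of $I_\Omega$ is a disjoint union of $O(\log N)$ of these dyadic intervals and at most two intervals of length $O(N^{-2})$. For a disjoint family, no dyadic interval is used twice, and the short pieces contribute $O(N^{-3/2})$ in total. The Cauchy--Schwarz inequality now proves the claim. \qed

\section{Some auxiliary lemmas}

The first lemma is a finite-scale form of the Young--Lyons estimate \cite{Lyo}.

\begin{lemma}\label{young}
Let $q$ be an integrable function on an interval of length $O(1)$, with values in a unital Banach algebra and $\|q\|\le N$. Suppose that $\sum_J\|\int_Jq\|^2\le\varepsilon^2$ for all disjoint families of intervals, where $N^{-1}\le\varepsilon\le(\log N)^{-2}$. Then the propagator $\cT_J$ of $\cT'=q\cT$ over any subinterval $J$ satisfies $\|\cT_J-1\|\le2\varepsilon$, if $N$ is large.
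\end{lemma}

\begin{proof}
Put $E_J=\cT_J-1-\int_Jq$. If $J'$ and $J''$ are the left and right halves of $J$, then
\[
E_J=E_{J'}+E_{J''}+(\cT_{J''}-1)(\cT_{J'}-1).
\]
Let $s_l$ be the sum of $\|E_I\|$ over the dyadic subintervals $I$ of $J$ of generation $l$. Then $s_{l-1}\le s_l+\varepsilon^2+s_l^2$. At a generation $l=O(\log N)$ the lengths are below $N^{-4}$, and the Dyson series gives $s_l\lesssim N^{-2}$. Downward induction gives $s_0\le CN^{-2}+C\varepsilon^2\log N\le\varepsilon$.
\end{proof}

A \emph{generalized eigenfunction} at $E$ is a sequence $\psi_k\in L^2(\R)$ with $\|\psi_k\|\lesssim\la k\ra^2$ and $\la\psi,(K-E)e^{ik\theta}h_j\ra=0$ for all $k,j$.

\begin{lemma}\label{expansion}
Every generalized eigenfunction satisfies $\|H_0\psi_k\|\lesssim\la k\ra^3$. A nonzero one exists for spectrally almost every $E$.
\end{lemma}

\begin{proof}
The operator $\la x\ra^\mu H_0^{-1/2}$ is bounded. So the equation
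\[
(H_0+\omega k-E)\psi_k=-\sum_nV_n\psi_{k-n}
\]
first gives $\|H_0^{1/2}\psi_k\|\lesssim\la k\ra^3$, and then $\|H_0\psi_k\|\lesssim\la k\ra^3$. For $\psi$ in the domain of $K$, the same argument gives $\|H_0\psi_k\|\lesssim\la k\ra\|(K-i)\psi\|$. Since $H_0^{-1}$ is Hilbert--Schmidt, so is $\la D\ra^{-2}(K-i)^{-1}$.

We now apply the following expansion theorem \cite{PSW} with $A=\la D\ra^2$. Let $K$ and $A\ge1$ be self-adjoint, with $A^{-1}(K-i)^{-1}$ Hilbert--Schmidt. Then for spectrally almost every $E$ there is a nonzero $\psi$ in the dual of $\operatorname{Dom}A$ such that $\la\psi,(K-E)u\ra=0$ whenever $u\in\operatorname{Dom}K$ and $u,Ku\in\operatorname{Dom}A$.
\end{proof}

\begin{lemma}\label{period}
If $\mu<2/3$, then $|\partial_T\la h_j,U^nh_j\ra|\le C_j|n|^{5/2}$ for $n\in\Z$ and $\omega\in[\omega_0/2,3\omega_0]$.
\end{lemma}

\begin{proof}
Let $H(s)=H_0+V(\cdot,2\pi s)$, and let $\mathcal U(s,s')$ be the propagator of $i\partial_s\psi=TH(s)\psi$. Put $\psi(s)=\mathcal U(s,0)h_j$, so that $U^nh_j=\psi(n)$. Then
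\[
H(s)\psi(s)=\mathcal U(s,0)H(0)h_j+\int_0^s\mathcal U(s,s')\dot H(s')\psi(s')\,ds'.
\]
By interpolation, $\|\dot H\psi\|\lesssim(1+\|H\psi\|)^{\mu/2}$. Hence $\|H(s)\psi(s)\|\lesssim\la s\ra^{2/(2-\mu)}\le\la s\ra^{3/2}$. It remains to use $\partial_T\psi(n)=-i\int_0^n\mathcal U(n,s)H(s)\psi(s)\,ds$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bam} D. Bambusi, \emph{Reducibility of 1-d Schr\"odinger equation with time quasiperiodic unbounded perturbations}, I, Trans. Amer. Math. Soc. 370 (2018); II, Comm. Math. Phys. 353 (2017).
\bibitem{BGMR} D. Bambusi, B. Gr\'ebert, A. Maspero, D. Robert, \emph{Growth of Sobolev norms for abstract linear Schr\"odinger equations}, J. Eur. Math. Soc. 23 (2021).
\bibitem{BG} J. Bourgain, M. Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. 152 (2000).
\bibitem{CK} M. Christ, A. Kiselev, \emph{Absolutely continuous spectrum of Stark operators}, Ark. Mat. 41 (2003).
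\bibitem{CHM} J.-M. Combes, P. Hislop, E. Mourre, \emph{Spectral averaging, perturbation of singular spectra, and localization}, Trans. Amer. Math. Soc. 348 (1996).
\bibitem{Com} M. Combescure, \emph{The quantum stability problem for time-periodic perturbations of the harmonic oscillator}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 47 (1987).
\bibitem{Del} J.-M. Delort, \emph{Growth of Sobolev norms for solutions of time dependent Schr\"odinger operators with harmonic oscillator potential}, Comm. Partial Differential Equations 39 (2014).
\bibitem{EV} V. Enss, K. Veseli\'c, \emph{Bound states and propagating states for time-dependent Hamiltonians}, Ann. Inst. H. Poincar\'e Sect. A 39 (1983).
\bibitem{FGP} S. Fishman, D. Grempel, R. Prange, \emph{Chaos, quantum recurrences, and Anderson localization}, Phys. Rev. Lett. 49 (1982).
\bibitem{GY} S. Graffi, K. Yajima, \emph{Absolute continuity of the Floquet spectrum for a nonlinearly forced harmonic oscillator}, Comm. Math. Phys. 215 (2000).
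\bibitem{GT} B. Gr\'ebert, L. Thomann, \emph{KAM for the quantum harmonic oscillator}, Comm. Math. Phys. 307 (2011).
\bibitem{HW} E. Haus, Z. Wang, \emph{On the reducibility of the 1d quantum harmonic oscillator with a quasi-periodic bounded potential}, arXiv:2509.01484.
\bibitem{How79} J. Howland, \emph{Scattering theory for Hamiltonians periodic in time}, Indiana Univ. Math. J. 28 (1979).
\bibitem{How89} J. Howland, \emph{Floquet operators with singular spectrum}, I, II, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 50 (1989).
\bibitem{LL} Z. Liang, J. Luo, \emph{Reducibility of 1-d quantum harmonic oscillator equation with unbounded oscillation perturbations}, arXiv:2003.12951.
\bibitem{Lyo} T. Lyons, \emph{Differential equations driven by rough signals (I): an extension of an inequality of L. C. Young}, Math. Res. Lett. 1 (1994).
\bibitem{Mas} A. Maspero, \emph{Growth of Sobolev norms in linear Schr\"odinger equations as a dispersive phenomenon}, arXiv:2101.09055.
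\bibitem{PSW} T. Poerschke, G. Stolz, J. Weidmann, \emph{Expansions in generalized eigenfunctions of selfadjoint operators}, Math. Z. 202 (1989).
\bibitem{SS} B. Simon, T. Spencer, \emph{Trace class perturbations and the absence of absolutely continuous spectra}, Comm. Math. Phys. 125 (1989).
\bibitem{Wan} W.-M. Wang, \emph{Pure point spectrum of the Floquet Hamiltonian for the quantum harmonic oscillator under time quasi-periodic perturbations}, Comm. Math. Phys. 277 (2008).
\bibitem{WL} Z. Wang, Z. Liang, \emph{Reducibility of 1D quantum harmonic oscillator perturbed by a quasiperiodic potential with logarithmic decay}, Nonlinearity 30 (2017).
\bibitem{XLWL} J. Xu, J. Luo, Z. Wang, Z. Liang, \emph{Reducibility of 1-D quantum harmonic oscillator with new unbounded oscillatory perturbations}, arXiv:2311.18384.
\end{thebibliography}

\end{document}
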